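\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\im}{{\rm Im\,}}
\newcommand{\s}{\underline{s}}
\newcommand{\tef}{transcendental entire function}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Do Baker domains have escaping boundary points?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every point of a Baker domain of a {\tef} tends to infinity under iteration, and Rippon and Stallard asked whether at least one boundary point must do the same. We show that this is so for every Baker domain. We obtain the same conclusion for every immediate attracting or parabolic basin from which infinity is accessible. The proof is based on a study of gulfs, which were used by Rempe, Rippon and Stallard to determine the speed of points on Devaney hairs.
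\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a {\tef}, with iterates $f^n$, $n\in\N$. The {\it Fatou set} $F(f)$ is the largest open set on which the iterates form a normal family, and the {\it Julia set} is $J(f)=\C\setminus F(f)$. We refer to~\cite{Ber} for their basic properties. The {\it escaping set}
\[
I(f)=\{z: f^n(z)\to\infty \text{ as } n\to\infty\}
\]
was shown by Eremenko~\cite{E} to meet $J(f)$ and to satisfy $\partial I(f)=J(f)$; see~\cite{BR} for a survey.

A {\it Baker domain} of $f$ is a periodic component $U$ of $F(f)$ that lies in $I(f)$. Its boundary lies in the Julia set, where orbits need not follow those in~$U$. Rippon and Stallard~\cite{RS18} asked whether every Baker domain has at least one boundary point in $I(f)$.

The first positive results used harmonic measure. It was shown in~\cite{RS11} that almost every boundary point of an invariant Baker domain escapes if the domain contains an orbit with $|z_{n+1}|\ge K|z_n|$, where $K>1$. The following result was proved in~\cite[Theorem~1.1]{RS18}.

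\begin{theorem}\label{RSth}
Let $U$ be an invariant Baker domain of a {\tef} $f$. If $f$ is univalent in $U$, then $\partial U\setminus I(f)$ has harmonic measure zero with respect to~$U$.
\end{theorem}

Baker domains are classified as hyperbolic, simply parabolic or doubly parabolic. Bara\'nski, Fagella, Jarque and Karpi\'nska~\cite{BFJK} extended Theorem~\ref{RSth} to those of the first two types on which $f$ has finite degree or, more generally, for which the associated inner function is analytic at its Denjoy--Wolff point. They also showed that this approach cannot answer the question: for a doubly parabolic Baker domain of finite degree, it is the {\it escaping} boundary points that have harmonic measure zero. For $f(z)=z+e^{-z}$, Fagella and Jov\'e~\cite{FJ} showed that such points exist but none of them is accessible from the Baker domain. They obtained escaping boundary points for further Baker domains and basins in~\cite{JF}, under conditions on the orbits of the singular values.

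Our main result answers the question in full.

\begin{theorem}\label{main}
Let $U$ be a Baker domain of a {\tef}~$f$. Then $\partial U\cap I(f)\neq\emptyset$.
\end{theorem}

We deduce Theorem~\ref{main} from Theorem~\ref{RSth} and the following result. We say that $\infty$ is {\it accessible} from $U$ if $U$ contains a curve that tends to~$\infty$.

\begin{theorem}\label{general}
Let $U$ be an invariant Fatou component of a {\tef} $f$, and suppose that one of the following holds:
\begin{itemize}
\item[(a)] $f:U\to U$ has infinite degree;
\item[(b)] $f:U\to U$ has finite degree at least $2$, and $\infty$ is accessible from~$U$.
\end{itemize}
Then $\partial U\cap I(f)\ne\emptyset$.
\end{theorem}

{\it Remarks.}\quad 1. The degree of $f$ on an invariant attracting or parabolic basin is never~$1$. So Theorem~\ref{general} applies to all such basins from which $\infty$ is accessible. It says nothing about Siegel discs.

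2. Some hypothesis such as accessibility is needed in~(b), since $U$ could otherwise be bounded.

We take the notion of a gulf from the work of Rempe, Rippon and Stallard on Devaney hairs~\cite[Sections~5 and~6]{RRS}. They cut a tract along circles (vertical lines in their coordinates) and applied the length--area method, in the form of Ahlfors' distortion theorem, to show that points on a hair are fast escaping. They found that this can be obstructed by {\it gulfs}, which are parts of the tract cut off by cross cuts that do not separate a base point from~$\infty$. (The term goes back to~\cite{EL}.) They therefore assumed that the gulfs are bounded. In case~(b) we construct a domain that plays the role of the tract, with an arc of its prime ends in the role of the hair. We have no bound on its gulfs. We show instead that the dynamics pulls gulfs back into gulfs, and then use the length--area method to show that almost every point of this arc leaves them for good.

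In Section~2 we collect some facts about conformal maps and estimate the lengths of pullbacks of curves. In Section~3 we prove Theorem~\ref{general}(a). Section~4 contains the argument involving gulfs, and in Section~5 we complete the proofs of Theorems~\ref{general} and~\ref{main}.

\section{Background}

An invariant Fatou component $U$ of a {\tef} is simply connected~\cite{Ba}. Either $f:U\to U$ is a proper map, of finite degree, or it takes every value in $U$, with at most two exceptions, infinitely often~\cite{Bo}. In the second case we say that the degree is infinite.

We use the following classical results of Koebe, Lindel\"of, Fatou, F.~and M.~Riesz, and Wolff; see~\cite[Chapters~1 and~2]{Po}. In this lemma, boundaries, lengths and diameters are taken in the sphere.

\begin{lemma}\label{conf}
Let $\phi$ be a conformal map of the upper half-plane $\HH$ onto a domain $\Omega\subset\C$.
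\begin{itemize}
\item[(a)] If a curve in $\Omega$ tends to a boundary point $\zeta$, then its preimage tends to a point of $\partial\HH$ at which $\phi$ has angular limit~$\zeta$.
\item[(b)] The diameter of the preimage of a curve in $\Omega$ tends to $0$ with the diameter of the curve.
\item[(c)] The map $\phi$ has an angular limit almost everywhere, and each value occurs as an angular limit only on a set of measure zero.
\item[(d)] There exist $u_j\to\infty$ such that the lengths of the images of the semicircles $\{w\in\HH:|w|=u_j\}$ tend to~$0$.
\end{itemize}
\end{lemma}

We also need two consequences of the absence of poles.

\begin{lemma}\label{entire}
Let $f$ be a non-constant entire function.
\begin{itemize}
\item[(a)] If $\Gamma\subset\C$ is a Jordan curve and $h:\Gamma\to\C$ is continuous with $f\circ h={\rm id}$, then $h$ extends to a conformal map of the interior of $\Gamma$ onto the interior of $h(\Gamma)$, again with $f\circ h={\rm id}$.
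\item[(b)] If $K$ is compact and $f(K)$ misses an unbounded connected set $Z$, then $f(V)$ misses $Z$ for each bounded component $V$ of $\C\setminus K$.
\end{itemize}
\end{lemma}

Part~(a) follows from the argument principle, as $f$ is injective on the Jordan curve $h(\Gamma)$. Part~(b) holds because $f(V)$ is bounded and open, with boundary in $f(K)$.

We now pull back curves in $U$, labelling them by finite {\it addresses} $\s=s_1\ldots s_n$. This gives a geometric coding tree in the sense of~\cite{PZ}. We write $|\s|=n$, $\sigma\s=s_2\ldots s_n$ and $\s|k=s_1\ldots s_k$, and denote the empty address by~$\emptyset$. Let $\ell$ denote length in the metric $\rho(z)|dz|$, where
\[
\rho(z)=\frac{1}{(|z|+e)\ln(|z|+e)}.
\]
In this metric the plane has finite area, and bounded sets are the same as in the Euclidean metric.

\begin{lemma}\label{tree}
Let $U$ be an invariant Fatou component on which $f$ has degree $d$, where $2\le d\le\infty$. There exist points $z_{\s}\in U$ and curves $\gamma_{\s}\subset U$ (the latter for $\s\ne\emptyset$), indexed by the finite addresses with entries in $\{i\in\N:i\le d\}$, such that
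\begin{itemize}
\item[(a)] $\gamma_{\s i}$ is a non-constant curve from $z_{\s}$ to $z_{\s i}$ that contains no critical value of any iterate of~$f$;
\item[(b)] $f(z_{\s})=z_{\sigma\s}$ for $|\s|\ge1$, and $f\circ\gamma_{\s}=\gamma_{\sigma\s}$ for $|\s|\ge2$;
\item[(c)] distinct addresses of the same length give distinct points $z_{\s}$;
\item[(d)] for each $i$ there is a constant $C_i$ such that
\[
\sum_{|\s|=n-1}\ell(\gamma_{\s i})^2\le C_in^2,\quad\text{for }n\in\N.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By a change of variables, the function
\[
Q(w)=\sum_{n=1}^\infty\frac1{n^2}\sum_{f^n(z)=w}\frac{\rho(z)^2}{|(f^n)'(z)|^2}
\]
is integrable over $\C$. Call a segment {\it good} if $Q$ is integrable along it and it misses the countably many critical values of the iterates. By Fubini's theorem, $[a,b]$ is good for almost every pair $(a,b)$. So there is a null set $\mathcal N$ such that, for $a\notin\mathcal N$, the segment $[a,b]$ is good for almost every~$b$. By moving the intermediate vertices of a polygonal path slightly, we can join any two points of $U\setminus\mathcal N$ by a path in $U$ made of good segments.

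Choose $z_\emptyset\in U\setminus(\mathcal N\cup f(\mathcal N))$ with $d$ distinct preimages $z_1,z_2,\ldots$ in $U$, and join $z_\emptyset$ to $z_i$ by a non-constant path $\gamma_i$ of this kind. If $f^n(z)=z_\emptyset$, then $\gamma_i$ has a unique lift under $f^n$ starting at~$z$. Indeed, by the Cauchy--Schwarz inequality, any partial lift $\tilde\gamma$ satisfies
\begin{equation}\label{CS}
\ell(\tilde\gamma)^2\le n^2\,{\rm length}(\gamma_i)\int_{\gamma_i}Q(w)\,|dw|,
\end{equation}
so it converges to a finite point, which is not critical. The lift lies in $F(f)$, so it lies in $U$ if $z$ does.

Inductively, let $\gamma_{\s i}$ be the lift of $\gamma_i$ under $f^{|\s|}$ starting at $z_{\s}$, and let $z_{\s i}$ be its endpoint. Parts (a), (b) and~(c) follow from the uniqueness of lifts. For the same reason, lifts of $\gamma_i$ under $f^n$ with different starting points differ at each parameter value. Hence the right-hand side of~\eqref{CS} bounds the sum of $\ell(\tilde\gamma)^2$ over all these lifts, which gives~(d).
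\end{proof}

\section{Components of infinite degree}

When the degree is infinite, we have enough preimages to keep backward orbits out of any given disc.

\begin{proof}[Proof of Theorem~\ref{general}(a)]
We use Lemma~\ref{tree} with $d=\infty$. Choose integers $d_n\ge2$ that tend to $\infty$ so slowly that, for some constant $A$,
\[
C_1+\dots+C_{d_n}\le An,\quad\text{for }n\in\N.
\]
For each $R$, the number of solutions of $f(z)=a$ with $|z|<R$ is bounded independently of~$a$. So there exist $R_n\ge0$ with $R_n\to\infty$ such that no point has more than $d_n-2$ preimages in $\{z:|z|<R_n\}$.

Fix $M\in\N$. We choose a random address $\s=s_1\ldots s_M$, working from right to left. Suppose that $\underline t=s_{n+1}\ldots s_M$ has been chosen. The points $z_{i\underline t}$, $1\le i\le d_n$, are distinct preimages of $z_{\underline t}$, so at least two of them have modulus at least~$R_n$. Let $s_n$ be one of the first two such values of $i$, each with probability $1/2$. Then
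\begin{equation}\label{large}
|f^{n-1}(z_{\s})|\ge R_n,\;\text{ for }1\le n\le M,\quad\text{and}\quad f^M(z_{\s})=z_\emptyset.
\end{equation}
The probability that $\s|n$ equals a given address is at most $2^{-n}$. By Lemma~\ref{tree}(d), the expected value of $\ell(\gamma_{\s|n})^2$ is therefore at most $An^32^{-n}$. Hence there is a choice of $\s$ for which
\[
\sum_{n=1}^M\ell(\gamma_{\s|n})\le\sum_{n=1}^\infty(An^32^{-n})^{1/2}<\infty.
\]
Let $\zeta_M=z_{\s}$ for this choice. The curves $\gamma_{\s|n}$ join $z_\emptyset$ to $\zeta_M$, so the sequence $(\zeta_M)$ is bounded and has a limit point $\zeta\in\overline U$. By~\eqref{large}, $\zeta\in I(f)$.

If $\zeta$ were in $U$, then by normality $f^n\to\infty$ uniformly near $\zeta$. This is impossible since $f^M(\zeta_M)=z_\emptyset$. Thus $\zeta\in\partial U$.
\end{proof}

\section{Gulfs and escaping points}

We deduce Theorem~\ref{general}(b) from the following result.

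\begin{theorem}\label{chain}
Let $f$ be a {\tef}, let $\lambda,\delta>1$, and let $\Phi$ be a univalent function on $\{w\in\HH:|w|<\delta\}$ such that
\[
f(\Phi(w/\lambda))=\Phi(w).
\]
Suppose that $\Phi$ has a finite angular limit $p$ at $0$ and angular limit $\infty$ at~$1$. Then the cluster set of $\Phi$ at $0$ contains uncountably many points of $I(f)$.
\end{theorem}

We begin by constructing our substitute for a tract. Put $\Delta=\Phi(i(0,1])$ and
\[
\Gamma_n(t)=\Phi(\lambda^{-n}e^{i\pi(1-t)/2}),\quad\text{for }0\le t<1,\ n\ge0.
\]
The $\Gamma_n$ are disjoint simple curves that start on $\Delta$. Since $f\circ\Gamma_{n+1}=\Gamma_n$, each of them tends to~$\infty$. Also, $\Gamma_n(t)\to p$ as $n\to\infty$, locally uniformly in $t$, and $f(p)=p$. Let $Y$ be the set of finite limits of sequences $z_k\in\Gamma_{n_k}$ with $n_k\to\infty$. Then $Y$ is closed, $p\in Y$ and $f(Y)\subset Y$. The set $Y$ lies in the cluster set of $\Phi$ at $0$, so it misses the range of~$\Phi$.

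For $n\ge1$, the curves $\Gamma_0$ and $\Gamma_n$, the arc of $\Delta$ between them and the point $\infty$ form a Jordan curve in the sphere. Let $\Omega_n$ be the complementary component that contains the image of the quarter annulus $\{\lambda^{-n}<|w|<1,\ 0<\arg w<\pi/2\}$. Since $\Gamma_n$ is a cross cut of $\Omega_{n+1}$, these domains increase to a simply connected domain $\Omega$. It misses $Y$, and its finite boundary is $\Gamma_0\cup\Delta\cup Y$. Note that
\begin{equation}\label{leave}
\text{each compact subset of }\Omega\cup\Gamma_0\cup\Delta\text{ misses }\Gamma_n\text{ for large }n.
\end{equation}

The arc $\Gamma_0\cup\Delta$ is a free boundary arc of $\Omega$, with distinct ends $\infty$ and~$p$. So, by Lemma~\ref{conf}(a), there is a conformal map $\phi:\HH\to\Omega$ that takes $(-\infty,0)$ homeomorphically onto $\Gamma_0\cup\Delta$ and has angular limits $p$ at $0$ and $\infty$ at~$\infty$. We use $\phi$ to regard
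\[
L=(0,\infty)
\]
as an arc of prime ends of $\Omega$. Thus statements such as `$z\in\Omega$ is near $x\in L$' or `the curve $c$ ends at $x\in L$' always refer to the half-plane.

Points of $\overline{\Omega_n}$ of large modulus can be joined to $\Gamma_0$ in $\Omega$ by arcs of small spherical diameter. So, by Lemma~\ref{conf}(b), $\overline{\Omega_n}$ does not accumulate at any point of~$L$. Hence a curve in $\Omega$ that ends on $L$ meets $\Gamma_n$ for all large $n$. If it has a finite limit in the plane, then this limit is in~$Y$.

A {\it transversal} is a cross cut of $\Omega$ from a point of $\Gamma_0\setminus\Delta$ to a point of~$L$. It divides $\Omega$ into a part $\Omega^-$, which adjoins $\Delta$, and a part $\Omega^+$. We count crossings of directed paths with sign, in such a way that crossing a transversal from $\Omega^-$ to $\Omega^+$ counts as~$+1$.

\begin{lemma}\label{count}
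Let $m\ge2$. Let $c$ be a simple curve in $\Omega\setminus\overline{\Omega_m}$ from a point $y\in\Gamma_m\cap\Omega$ to a point $x\in L$, with a finite limit in the plane, and suppose that $f(\overline c)\cap\Gamma_0=\emptyset$. Let $P$ be the cross cut that follows $\Gamma_m$ up to $y$ and then follows $c$, and let $\mathcal R$ be the component of $\Omega\setminus P$ that adjoins $(0,x)$.

Let $\tau$ be a path through $\Omega$ from a point of $\Gamma_0\setminus\Delta$ to a point $w\in\Omega\setminus f(P)$. Then the number $N(w)$ of solutions of $f(z)=w$ in $\mathcal R$, counted with multiplicity, is the signed number of times that $f(P)$ crosses~$\tau$. In particular, $N$ is constant on each path in $\Omega\setminus f(P)$.
\end{lemma}

\begin{proof}
For large $k$, the arc of $\Gamma_k$ up to its first meeting with $c$ cuts off from $\mathcal R$ a bounded Jordan domain $\mathcal R_k$ that adjoins~$\Gamma_m$. By~\eqref{leave}, each point of $\mathcal R$ lies in $\mathcal R_k$ for all large~$k$.

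The closed curve $f(\partial\mathcal R_k)$ misses the unbounded curve $\Gamma_0$, so it has winding number $0$ about the starting point of~$\tau$. Its winding number about $w$ is therefore given by its crossings of~$\tau$. For large $k$, these are just the crossings by $f(P)$, since $\tau$ misses $\Delta$, $\Gamma_{k-1}$ and a neighbourhood of the final point of $f(P)$, which is in~$Y$. The result follows from the argument principle. (The sign can be checked by replacing $f$ with the identity.)
\end{proof}

We use this to show that $f$ acts on $L$ as it would on a hair, moving all points towards~$\infty$.

\begin{lemma}\label{action}
There is an increasing analytic diffeomorphism $h$ of $L$ onto itself, with $h(x)<x$ for $x\in L$, whose analytic extension satisfies $f(h(z))=z$ for $z\in\Omega$ near~$L$.
\end{lemma}

\begin{proof}
By Lemma~\ref{conf}(c), almost every $x\in L$ is the end of a transversal $\beta$ with a finite limit $\zeta$ such that $f(\zeta)\neq\zeta$. Fix such a transversal, and note that $\zeta\ne p$. Let $c$ be the part of $\beta$ after its last point $y$ on~$\Gamma_m$. Since $f(\zeta)\in Y\setminus\{\zeta\}$, we can take $m\geq 2$ so large that $f(\overline c)$ misses $\overline\beta\cup\Gamma_0$.

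For $w\in c$, we apply Lemma~\ref{count} with $\tau$ the part of $\beta$ up to~$w$. The path $f(c)$ does not cross~$\tau$. The rest of $f(P)$ is an initial arc of $\Gamma_{m-1}$, which starts in $\Omega^-$ and misses $c$, so its signed number of crossings is $0$ or~$1$. Thus $N$ is constant on $c$ and at most~$1$.

Let $t_k$ be the first parameter at which $\Gamma_k$ meets~$\beta$. Since $p\notin\overline\beta$, we have $t_k\to1$, so $t_{k+1}>t_k$ for infinitely many~$k$. We consider only large indices of this kind. For these, $\Gamma_k(t_k)$ lies in $c$ and its preimage $\Gamma_{k+1}(t_k)$ lies in~$\mathcal R$. Hence $N=1$ on $c$, and the unique preimage $h(w)\in\mathcal R$ of $w\in c$ depends continuously on~$w$. On $\Delta$ and on the arcs $\Gamma_k([0,t_k])$, we define $h$ by $h(\Phi(w))=\Phi(w/\lambda)$. The two definitions agree at the points $\Gamma_k(t_k)$.

Fix one such $k$. Let $\beta'$ be the cross cut that follows $\Gamma_k$ up to $\Gamma_k(t_k)$ and then follows $c$, and let $V$ be the component of $\Omega\setminus\beta'$ adjoining $(0,x)$. The curve $h(\beta')$ is simple. Its limit set in the sphere is connected and lies in $f^{-1}(\zeta)\cup\{\infty\}$, so it is a single point $\zeta'$, different from $p$ and~$\zeta$. The final part of $h(\beta')$ lies in $\mathcal R$ and meets infinitely many of the curves~$\Gamma_n$. Hence $\zeta'\in Y\cup\{\infty\}$ and, by Lemma~\ref{conf}(a), $h(\beta')$ is a cross cut that ends at a point $x'\in(0,x)$. Let $V'$ be the component of its complement adjoining $(0,x')$.

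For larger indices $l$ of the same kind, the arcs $\Gamma_l([0,t_l])$ cut off bounded Jordan domains from~$V$. By Lemma~\ref{entire}(a), $h$ maps these conformally onto the domains cut off from $V'$ by the arcs $\Gamma_{l+1}([0,t_l])$. Letting $l\to\infty$ and using~\eqref{leave}, we obtain a conformal map $h:V\to V'$. In the half-plane, $V$ and $V'$ are Jordan domains. So $h$ extends to an increasing homeomorphism $[0,x]\to[0,x']$ which, by reflection, is conformal at each point of $(0,x)$. The maps given by different choices of $\beta$ agree on the part of $\Delta$ near $p$, and hence near their common part of~$L$. We therefore have an analytic map $h:L\to L$ with $h'>0$, and with $h(x)<x$ almost everywhere.

Suppose that $h(x_0)=x_0$. Then $x_0$ is a parabolic fixed point of the local inverse $h^{-1}$, which represents $f$, and the points of $L$ just to the left of $x_0$ lie in an attracting petal; see~\cite[Section~10]{Mi}. This petal contains a point of some $\Gamma_n$ whose whole orbit under $f$ remains in $\Omega$. This is impossible, since $f^n(\Gamma_n)=\Gamma_0$. So $h(x)<x$ throughout~$L$.

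Finally, suppose that $h$ is not surjective. Then we can choose $x$ and $P$ as above with $h(L)\subset(0,x)$. Let $\beta_j$ denote the images under $\phi$ of the semicircles in Lemma~\ref{conf}(d). For large $j$ they are transversals, and they tend to $\infty$ uniformly because their starting points on $\Gamma_0$ do. So some $\beta_j$ misses the bounded set $f(P)$, and $N=0$ on $\beta_j$ by Lemma~\ref{count}. But $h$ maps the points near the end of $\beta_j$ into $\mathcal R$, which is a contradiction.
\end{proof}

Put $g=h^{-1}:L\to L$. Then $g^n(x)\to\infty$ for $x\in L$. If $\phi$ has a finite angular limit $\zeta$ at $x$, then it has angular limit $f^n(\zeta)$ at $g^n(x)$. This does not yet show that $\zeta$ escapes, because $\Omega$ may have gulfs, arbitrarily far along $L$, that reach back to a fixed disc.

Let $D=D(0,R)$, where $R>|\Gamma_0(0)|+1$ and $\partial D$ contains no fixed point of~$f$. Let $T$ be the part of $\Gamma_0$ after its last point in $\overline D$, and let $E$ be the component of $\Omega\setminus\overline D$ that adjoins~$T$. The components $C$ of $\Omega\cap\partial E$ are cross cuts of $\Omega$ lying in $\partial D$, which we call {\it entrances}. The {\it gulf} with entrance $C$ is the component $G$ of $\Omega\setminus C$ that does not contain~$E$. The set $\Omega\setminus E$ is the disjoint union of the sets $G\cup C$.

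For large $j$, the transversal $\beta_j$ lies in~$E$. So each gulf is bounded in the half-plane and lies on one side of~$\beta_j$. If it lies beyond $\beta_j$, then both ends $a<b$ of its entrance are in $L$, and we call $(a,b)$ its {\it shadow}. The shadows are disjoint, and we use them to order these gulfs and their entrances. Until the end of the proof of Lemma~\ref{nested}, we assume that there are gulfs beyond every~$\beta_j$.

Given such an entrance $C$, let $\tau$ be a simple arc in $E$ from $T$ to a point of~$C$. It divides the simply connected domain $S=\C\setminus(\overline D\cup T)$ into a bounded part $S^-$ and an unbounded part~$S^+$. If we continue $\tau$ along $C$, then we obtain a transversal, with sides~$\Omega^\pm$. Each component of $E\setminus\tau$ adjoins a side of $\tau$, so
\begin{equation}\label{sides}
E\cap\Omega^-=E\cap S^-\quad\text{and}\quad E\cap\Omega^+=E\cap S^+.
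\end{equation}
Hence the entrances occur in the same order along $\partial D$ as along~$L$. It follows that the entrances beyond $\beta_j$ shrink to a single point $q\in\partial D$ as $j\to\infty$. Their endpoints are in $Y$, so $q$ and $f(q)$ are in $Y$ and not in~$\Gamma_0$. Also, $f(q)\neq q$. If $f(q)\in\partial D$, then we cut off a small piece of $D$ near $f(q)$ by a chord. This does not change the gulfs beyond $\beta_j$ for large $j$, since their entrances are near $q$, and we still have $D\supset D(0,R-1)$.

We can now choose a small $r>0$ such that
\begin{equation}\label{away}
\overline{D(q,2r)}\cap\Gamma_0=\emptyset\quad\text{and}\quad f(\overline{D(q,2r)})\cap(\partial D\cup\Gamma_0)=\emptyset.
\end{equation}
Fix $j_0$ so large that $\beta_{j_0}\subset E$ and the entrances beyond $\beta_{j_0}$ lie in $D(q,r)$ and miss~$\Gamma_1$. We call these entrances and their gulfs {\it late}.

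\begin{lemma}\label{extend}
Let $G$ be a late gulf, with entrance $C$ and shadow $(a,b)$. Then $h$ extends from the points near $[a,b]$ to a continuous map $G\cup C\to\Omega$ with $f\circ h={\rm id}$. It maps $C$ to a cross cut from $h(a)$ to $h(b)$, and maps $G$ conformally onto the domain that this cuts off.
\end{lemma}

\begin{proof}
Let $m$ be the least index for which $\Gamma_m$ meets an entrance $C^*$ that is equal to $C$ or later than~$C$. Then $m\ge2$. Let $b^*\ge b$ be the right end of $C^*$, and let $c$ be the arc of $C^*$ from its last point $y$ on $\Gamma_m$ to~$b^*$. By~\eqref{away}, Lemma~\ref{count} applies. The path $f(P)$ consists of the arc of $\Gamma_{m-1}$ up to $f(y)$, followed by~$f(c)$. Both miss $C$, so $N$ is constant on~$C$.

Let $w\in C$, and let $\tau$ be a simple arc in $E$ from $T$ to $w$ that avoids~$f(y)$. We use the notation of~\eqref{sides}. The signed number of crossings of $\tau$ by the arc of $\Gamma_{m-1}$ is $1$ if $f(y)\in\Omega^+$, and $0$ otherwise. By~\eqref{away}, the path $f(\overline c)$ lies either in $D$ or in~$S$. So its signed number of crossings is at most $1$, with equality only if $f(y)\in S^-$. Thus $N(w)\le1$ unless $f(y)\in\Omega^+\cap S^-$.

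Suppose that $f(y)\in\Omega^+$, and consider the arc of $\Gamma_{m-1}$ that leads to $f(y)$ from the last preceding point on~$\tau$. It starts in $E$ and lies in $\Omega^+$, so it meets no entrance, by the choice of~$m$. Hence $f(y)\in E\cap\Omega^+\subset S^+$. So $N(w)\le1$ in all cases.

If $w$ is near either end of $C$, then $h(w)\in\mathcal R$, because $h(a)<h(b)<b^*$. Hence $N=1$ on $C$, and the unique preimage in $\mathcal R$ gives a continuous extension of $h$ along~$C$. We now join two points near the ends of $C$ by an arc in $G$ near $[a,b]$, and apply Lemma~\ref{entire}(a) to the resulting Jordan curve.
\end{proof}

By Lemma~\ref{conf}(b), only finitely many gulfs have spherical diameter greater than a given $\eps>0$ in the half-plane. So, after shrinking the neighbourhood of $L$ in Lemma~\ref{action}, we can regard $h$ as a single continuous map on the union of this neighbourhood with all the late gulfs and their entrances. By~\eqref{away},
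\begin{equation}\label{far}
h(C)\cap\overline{D(q,2r)}=\emptyset,\quad\text{for each late entrance }C.
\end{equation}
In particular, $h(C)$ meets no late entrance.

The next lemma shows that an orbit far along $L$ can be in a gulf only if it was in one at the previous step.

\begin{lemma}\label{nested}
There exists $j_1\ge j_0$ such that, if $G$ is a gulf beyond $\beta_{j_1}$ with entrance $C$, then $h(G\cup C)$ lies in a late gulf.
\end{lemma}

\begin{proof}
Call a late entrance {\it free} if it does not lie in $h(G')$ for any late gulf~$G'$. By~\eqref{far}, a free entrance misses all the sets $h(G'\cup C')$.

There are free entrances beyond every~$\beta_j$. Otherwise, for some large $j$, each gulf $G$ beyond $\beta_j$ lies in $h(G')$ for some late gulf $G'$, so $f(G)\subset G'$. As $g(x)>x$, the gulf $G'$ is also beyond~$\beta_j$. By induction, $f^n(G)\subset\Omega$ for all $n$, which is impossible because $G$ meets some~$\Gamma_n$.

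Fix a free entrance~$C_1$. Take $j_1$ so large that, for each gulf $G$ beyond $\beta_{j_1}$ with shadow $(a,b)$, the interval $[h(a),h(b)]$ lies to the right of the ends of~$C_1$. Given such a gulf, choose a free entrance $C_2$ whose ends lie to the right of this interval.

Suppose that $h(C)$ does not lie in a late gulf. By~\eqref{far}, it then misses all late gulfs, so its points near $h(a)$ are in~$E$. The points of $G$ next to $C$ lie in $D$, so there is a point
\[
z\in h(G)\cap E\quad\text{with}\quad f(z)\in D.
\]

For $i=1,2$, choose $z_i\in C_i$ so near to an end of $C_i$ that $z_i=h(w_i)$, where $w_i$ is near $L$ and beyond~$\beta_{j_0}$. Since $C_i$ is free, $w_i\in E$. Join $w_1$ to $w_2$ by a path near $L$, and replace its passages through the finitely many gulfs that it meets by arcs of their entrances. Let $\alpha$ be the image of the resulting path under~$h$. Then $\alpha$ joins $z_1$ to $z_2$ in $\Omega$, and $f(\alpha)\subset\overline E\cap\Omega$. In particular, $\alpha$ misses $h(G)$.

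Complete $\alpha$ to a closed curve $K$ by adding the arc of $\partial D\cap D(q,r)$ from $z_2$ to~$z_1$. The image of this arc contains $w_1\notin D$, so it misses $D\cup\Gamma_0$, by~\eqref{away}. Thus $f(K)$ misses the unbounded connected set $D\cup\Gamma_0$. By Lemma~\ref{entire}(b), $K$ has winding number $0$ about~$z$.

On the other hand, take a path $\tau$ in $E$ from $T$ to $z$, and continue it in $h(G)$ to a point of $(h(a),h(b))$. The whole path misses $C_1$ and $C_2$ and ends between them, so $\alpha$ has signed crossing number $1$ with it. All these crossings are on $\tau$, and the rest of $K$ misses~$\tau$. Since $K$ misses the unbounded curve $T$, it has winding number $\pm1$ about~$z$. This contradiction shows that $h(C)$, and hence $h(G)$, lies in a late gulf.
\end{proof}

We are now ready to apply the length--area method.

\begin{proof}[Proof of Theorem~\ref{chain}]
Let $x\in L$ be a point at which $\phi$ has a finite angular limit~$\zeta$. Then $\zeta\in Y$. We show that, for almost every such $x$, the orbit of $\zeta$ visits $D$ only finitely often. The theorem then follows from Lemma~\ref{conf}(c), on letting $R\to\infty$ through a sequence.

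If $f^n(\zeta)\in D$ and $n$ is large, then the end of the vertical segment above $g^n(x)$ lies in a single gulf. So $g^n(x)$ is in the shadow of that gulf; it is not an end of the shadow, by Lemma~\ref{conf}(a). Hence there is nothing more to prove unless there are gulfs beyond every~$\beta_j$. In that case, let $Z$ be the set of points $x'\in L$ such that, for each $n\ge0$, the point $g^n(x')$ lies in the shadow of a gulf $G_n(x')$ beyond~$\beta_{j_1}$. If $f^n(\zeta)\in D$ infinitely often, then Lemma~\ref{nested} shows that $g^k(x)\in Z$ for some~$k$. As $g$ is a diffeomorphism, it is enough to show that, for each gulf $G$, the set
\[
Z_G=\{x\in Z:G_0(x)=G\}
\]
has measure $|Z_G|=0$.

Let $C_n(x)$ be the entrance of $G_n(x)$. By Lemma~\ref{nested}, $h$ maps $G_{n+1}(x)\cup C_{n+1}(x)$ into $G_n(x)$. So the open sets
\[
W_n=\bigcup_{x\in Z_G}h^n(G_n(x)),\quad n\ge0,
\]
are defined and decreasing, and $f^n$ is injective on~$W_n$. The sets
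\[
X_n=\{z\in W_n\setminus W_{n+1}:f^n(z)\in D(q,2r)\}
\]
are disjoint. For $M\in\N$, define a function $\rho_M$ on $\HH$ to be $|(f^n\circ\phi)'|$ on $\phi^{-1}(X_n)$, for $0\le n<M$, and $0$ elsewhere. Then
\[
\iint_{\HH}\rho_M^2\le4\pi r^2M.
\]

Choose $H$ greater than the height of $G$ in the half-plane, and let $x\in Z_G$. The vertical segment from $x+iH$ to $x$ has a last point on $h^n(C_n(x))$, after which it lies in $h^n(G_n(x))$ and eventually enters~$W_{n+1}$. The image of this final part under $f^n$ starts on $C_n(x)\subset D(q,r)$. Before the segment can enter $W_{n+1}$, the image must meet one of the cross cuts $h(C_{n+1}(x'))$, $x'\in Z_G$, and so it must leave $D(q,2r)$, by~\eqref{far}. Thus each $X_n$ contributes at least $r$ to the $\rho_M$-length of the segment. By the Cauchy--Schwarz inequality,
\[
(Mr)^2|Z_G|\le\int_{Z_G}\left(\int_0^H\rho_M(x+it)\,dt\right)^2dx\le4\pi r^2MH.
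\]
Letting $M\to\infty$, we obtain $|Z_G|=0$.
\end{proof}

\section{Components of finite degree and proof of Theorem~\ref{main}}

To apply Theorem~\ref{chain}, we need one accessible periodic point in~$\partial U$. The results of~\cite{JF} and~\cite{J} provide such points under conditions on the postsingular set, so we give a direct argument. It adapts the method of Przytycki and Zdunik~\cite{PZ}, which builds on work of Pesin and Katok~\cite{K}. We obtain the compactness needed for this method by a standard count of words that avoid a sparse list of subwords; compare~\cite{M}. For the ergodic theory used here, see~\cite{W}.

\begin{lemma}\label{periodic}
Let $U$ be an invariant Fatou component on which $f$ has degree at least~$2$. Then there exist $n\in\N$, a repelling fixed point $p$ of $f^n$ and a curve $\eta:[0,\infty)\to U$ tending to $p$, such that $f^n(\eta(t+1))=\eta(t)$ for $t\geq 0$.
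\end{lemma}

\begin{proof}
We use Lemma~\ref{tree}, with the entries $1$ and $2$ only. Put $\theta=9/10$. The number $b_k$ of addresses $\s$ of length $k$ with $\ell(\gamma_{\s})>\theta^k$ is at most $(C_1+C_2)k^2\theta^{-2k}$. Since $\theta^{-2}<3/2$, there exists $k_0$ such that
\[
\sum_{k\ge k_0}b_k(2/3)^{k-1}\le1/2.
\]
Call these addresses {\it bad} when $k\ge k_0$, and let $a_n$ be the number of addresses of length $n$ that contain no bad block of consecutive entries. By considering the last entry, we see that
\[
a_n\ge2a_{n-1}-\sum_{k=k_0}^nb_ka_{n-k},
\]
so $a_n\ge\frac32a_{n-1}$ by induction. Hence the set $\Sigma$ of two-sided sequences with no bad block is non-empty. It is compact and invariant under the shift $\sigma$, so it carries an ergodic invariant probability measure~$\mu$.

For $\s\in\Sigma$, write $\s|n=s_1\ldots s_n$. The curves $\gamma_{\s|n}$ lie in a fixed bounded set and have Euclidean length $O(\theta^n)$, uniformly in~$\s$. So they form a curve with a limit $\pi(\s)$, where $\pi$ is continuous and $f\circ\pi=\pi\circ\sigma$.

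We claim that
\begin{equation}\label{exponent}
\chi=\int\ln|f'\circ\pi|\,d\mu\ge\ln(1/\theta)>0.
\end{equation}
Since $f^{n-1}$ maps $\gamma_{\s|n}$ onto $\gamma_1$ or $\gamma_2$, there is a point $z\in\gamma_{\s|n}$ with $\ln|(f^{n-1})'(z)|\ge n\ln(1/\theta)-O(1)$. Also, $|f^j(z)-\pi(\sigma^j\s)|=O(\theta^{n-j})$ for $0\le j<n$. For each $A>0$, the function $v_A=\max\{\ln|f'|,-A\}$ is Lipschitz on bounded sets. Hence
\[
\sum_{j=0}^{n-2}v_A(\pi(\sigma^j\s))\ge n\ln(1/\theta)-O(1),
\]
uniformly in $\s$ and~$n$. We obtain~\eqref{exponent} by integrating, dividing by $n$, and letting $n\to\infty$ and then $A\to\infty$.

By the ergodic and recurrence theorems, we can choose $\s\in\Sigma$ that is a limit point of the sequence $(\sigma^{-n}\s)$ and for which the points $p_n=\pi(\sigma^{-n}\s)$ satisfy
\[
0<D_n=|(f^n)'(p_n)|=e^{n\chi+o(n)}.
\]
Then $|f'(p_n)|=D_n/D_{n-1}=e^{o(n)}$. As the points $p_n$ are bounded, there exists $\kappa>0$ such that the branch of $f^{-1}$ taking $p_{n-1}$ to $p_n$ is defined on $D(p_{n-1},\kappa|f'(p_n)|^2)$. Choose $r>0$ so small that
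\[
2r(n+1)^4/D_{n-1}<\kappa|f'(p_n)|^2,\quad\text{for }n\in\N,
\]
and put $r_n=r(n+2)/(n+1)$. Suppose that the branch $h_{n-1}$ of $f^{-(n-1)}$ taking $p_0$ to $p_{n-1}$ is defined on $D(p_0,r_{n-1})$. By Koebe's theorem, it maps $D(p_0,r_n)$ into $D(p_{n-1},2r(n+1)^4/D_{n-1})$, so $h_n$ is defined on $D(p_0,r_n)$. By induction, all the $h_n$ are defined on $V=D(p_0,r)$, and the diameters of the sets $h_n(V)$ tend to~$0$.

Take $m$ so large that $\gamma_{\s'|k}\subset D(p_0,r/2)$ whenever $k>m$, $\s'\in\Sigma$ and $\s'|m=\s|m$. Then take $n\geq 1$ such that $\s'=\sigma^{-n}\s$ satisfies $\s'|m=\s|m$ and $h_n(V)$ has diameter less than~$r/4$. Since $h_n(V)\subset D(p_0,3r/4)$, the iterates of $h_n$ converge in $V$ to a repelling fixed point $p$ of~$f^n$.

The curves $\gamma_{\s'|n+k}$, $k>m$, form a lift under $f^n$ of the curve formed by $\gamma_{\s|k}$, $k>m$. This lift tends to $p_n$, where $f^n$ is locally injective, so it is the lift given by~$h_n$. In particular, $h_n(z_{\s|m})=z_{\s'|n+m}$. Thus the curves $\gamma_{\s'|k}$, $m<k\le n+m$, form a path $\alpha$ in $U\cap V$ from $z_{\s|m}$ to $h_n(z_{\s|m})$. The paths $h_n^j(\alpha)$, $j\ge0$, together form a curve $\eta$ in $F(f)$, and hence in $U$, with the required properties.
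\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}(b)]
Let $n$, $p$ and $\eta$ be given by Lemma~\ref{periodic}. Since $F(f^n)=F(f)$ and $I(f^n)=I(f)$, we can assume that $n=1$. Let $\psi:\D\to U$ be conformal, so that $B=\psi^{-1}\circ f\circ\psi$ is a finite Blaschke product of degree at least~$2$. By Lemma~\ref{conf}(a), the curve $\psi^{-1}(\eta)$ tends to a point $\xi\in\partial\D$ at which $\psi$ has angular limit $p$. Clearly $B(\xi)=\xi$.

The point $\xi$ is not the Denjoy--Wolff point of~$B$. Otherwise, the forward images of a path in $U$ from a point $z$ to $f(z)$ would form a curve whose preimage tends to~$\xi$. This curve tends to $\infty$ or to a parabolic fixed point, and not to $p$, contrary to Lemma~\ref{conf}(a). Hence $\lambda=B'(\xi)>1$. So there is a conformal map $\varphi$ near $0$, with $\varphi(0)=\xi$, that takes real points into $\partial\D$ and points of $\HH$ into $\D$, and satisfies $B(\varphi(w/\lambda))=\varphi(w)$.

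Since $\infty$ is accessible from $U$, the map $\psi$ has angular limit $\infty$ at some point of~$\partial\D$. As $f\circ\psi=\psi\circ B$, and $B$ has no critical points on $\partial\D$, the same holds at all iterated preimages of this point under~$B$. There are infinitely many of these, so they accumulate at every point of the Julia set of $B$, and in particular at~$\xi$. Thus $\Phi=\psi\circ\varphi$ has angular limit $\infty$ at a small real point $w_0\neq0$. Replacing $f(z)$ by $\overline{f(\overline z)}$ if necessary, and rescaling the variable $w$, we can assume that $w_0=1$.

The hypotheses of Theorem~\ref{chain} now hold, and the finite points of the cluster set of $\Phi$ at $0$ lie in $\partial U$. Hence $\partial U\cap I(f)\ne\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By passing to an iterate, we can assume that $U$ is invariant. The forward images of a path in $U$ from a point $z$ to $f(z)$ form a curve that tends to $\infty$, so $\infty$ is accessible from~$U$. The result now follows from Theorem~\ref{RSth} if $f$ has degree~$1$ on $U$, and from Theorem~\ref{general} otherwise.
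\end{proof}

{\it Remark.}\quad The escaping points in Theorem~\ref{chain} are typical with respect to harmonic measure in $\Omega$, and not in~$U$. The domain $\Omega$ includes everything that lies between successive curves $\Gamma_n$, so a path in $\Omega$ can cross the Julia set. This is why the method can find points that are inaccessible from $U$, as it must for $f(z)=z+e^{-z}$.

\begin{thebibliography}{99}

\bibitem{Ba} I.N. Baker, Wandering domains in the iteration of entire functions, {\it Proc. London Math. Soc.} (3), 49 (1984), 563--576.

\bibitem{BFJK} K. Bara\'nski, N. Fagella, X. Jarque and B. Karpi\'nska, Escaping points in the boundaries of Baker domains, {\it J. Anal. Math.}, 137 (2019), 679--706.

\bibitem{Ber} W. Bergweiler, Iteration of meromorphic functions, {\it Bull. Amer. Math. Soc.}, 29 (1993), 151--188.

\bibitem{BR} W. Bergweiler and L. Rempe, The escaping set in transcendental dynamics, {\it Jahresber. Dtsch. Math.-Ver.}, 127 (2025), 1--141.

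\bibitem{Bo} A. Bolsch, Periodic Fatou components of meromorphic functions, {\it Bull. London Math. Soc.}, 31 (1999), 543--555.

\bibitem{E} A.E. Eremenko, On the iteration of entire functions, {\it Dynamical systems and ergodic theory}, Banach Center Publications 23, Warsaw, 1989, 339--345.

\bibitem{EL} A.E. Eremenko and M.Yu. Lyubich, Dynamical properties of some classes of entire functions, {\it Ann. Inst. Fourier (Grenoble)}, 42 (1992), 989--1020.

\bibitem{FJ} N. Fagella and A. Jov\'e, A model for boundary dynamics of Baker domains, arXiv:2202.04969.

\bibitem{J} A. Jov\'e, Periodic boundary points for simply connected Fatou components of transcendental maps, arXiv:2404.11094.

\bibitem{JF} A. Jov\'e and N. Fagella, Boundary dynamics in unbounded Fatou components, arXiv:2307.11384.

\bibitem{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, {\it Publ. Math. IH\'ES}, 51 (1980), 137--173.

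\bibitem{M} J.S. Miller, Two notes on subshifts, {\it Proc. Amer. Math. Soc.}, 140 (2012), 1617--1622.

\bibitem{Mi} J. Milnor, {\it Dynamics in One Complex Variable}, third edition, Princeton University Press, 2006.

\bibitem{Po} Ch. Pommerenke, {\it Boundary Behaviour of Conformal Maps}, Springer, 1992.

\bibitem{PZ} F. Przytycki and A. Zdunik, Density of periodic sources in the boundary of a basin of attraction for iteration of holomorphic maps: geometric coding trees technique, {\it Fund. Math.}, 145 (1994), 65--77.

\bibitem{RRS} L. Rempe, P.J. Rippon and G.M. Stallard, Are Devaney hairs fast escaping?, {\it J. Difference Equ. Appl.}, 16 (2010), 739--762.

\bibitem{RS11} P.J. Rippon and G.M. Stallard, Boundaries of escaping Fatou components, {\it Proc. Amer. Math. Soc.}, 139 (2011), 2807--2820.

\bibitem{RS18} P.J. Rippon and G.M. Stallard, Boundaries of univalent Baker domains, {\it J. Anal. Math.}, 134 (2018), 801--810.

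\bibitem{W} P. Walters, {\it An Introduction to Ergodic Theory}, Springer, 1982.

\end{thebibliography}
\end{document}
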